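\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}

\newtheorem*{mainresult}{Main result}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\K}{\mathbf{k}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}

\title{Ample cotangent bundles and the graph of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ample cotangent bundle, complete intersection, Frobenius morphism}
\subjclass[2020]{14M10, 14G17}

\begin{document}

\begin{abstract}
We give a short proof, by reduction modulo $p$, that in any smooth projective variety the general complete intersections of large multi-degree and of codimension at least their dimension have ample cotangent bundles.
\end{abstract}
\maketitle

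Ampleness of the cotangent bundle is a strong form of hyperbolicity, and for a long time it could be checked on few varieties other than curves. Brotbek and Darondeau~\cite{BD18} and Xie~\cite{Xie18,Xie16} showed that varieties with this property can be found in any ambient space. The aim of this paper is to derive their theorem from a dimension count and the basic properties of ample line bundles.

\begin{mainresult}
Let $M$ be a smooth projective variety and let $0\leq n\leq\dim(M)/2$. Then $M$ contains a smooth $n$-dimensional subvariety whose cotangent bundle is ample.
\end{mainresult}

By a theorem of Schneider~\cite{Sch92}, the bound on $n$ is optimal in complex projective space. The subvarieties in question are complete intersections, as Debarre~\cite{Deb05} had conjectured for $M=\PP^N$. Throughout, the ground field $\K$ is algebraically closed of any characteristic, varieties are irreducible, and \textsl{general} means ``in a dense Zariski-open subset of the parameter space''. The main result follows from the case $c=\dim(M)-n$ of the next statement.

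\begin{theo}\label{thm:ample}
Let $M$ be a smooth projective variety of dimension $N\geq1$, let $N/2\leq c\leq N$, and let $L_1,\dotsc,L_c$ be very ample line bundles on $M$. There is an integer $d_0$ such that, whenever $d_1,\dotsc,d_c\geq d_0$, general hypersurfaces $H_1\in|L_1^{d_1}|,\dotsc,H_c\in|L_c^{d_c}|$ meet in a smooth complete intersection with ample cotangent bundle.
\end{theo}

Theorem~0.1 of~\cite{BD18} concerns the case $L_1=\dotsb=L_c$ and the multi-degrees $\nu\cdot\boldsymbol\delta$, where $\boldsymbol\delta$ is a $c$-tuple of positive integers and $\nu\geq\nu(\boldsymbol\delta)$ is rational. We recover it with $\nu(\boldsymbol\delta)=d_0$ for every $\boldsymbol\delta$. For arbitrary $L_j$, Theorem~\ref{thm:ample} is the ``General Debarre Ampleness Conjecture'' of~\cite{Xie16}. It is proved there when the $L_j$ are almost proportional, and we know of no earlier proof in general. We do not compute $d_0$. For a single line bundle, the explicit values $N^{N^2}$ and $16c^2(2N)^{2N+2c}$ are due to Xie~\cite{Xie18,Xie16} and Deng~\cite{Den16} respectively.

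\medskip
Let us recall some related results. Debarre~\cite{Deb05} treated complete intersections in abelian varieties. In projective space, Brotbek settled the case of surfaces~\cite{Bro14}, and then the case of equal degrees when $c\geq3n-2$~\cite{Bro16}. For $c\geq2n-2$, Coskun and Riedl~\cite{CR20} obtained degree bounds which are quadratic in $n$. Etesse~\cite{Ete19} extended the method of~\cite{BD18} to Schur powers of the cotangent bundle.

Both known proofs in the full range $c\geq n$ construct negatively twisted symmetric differential forms on special complete intersections, and then have to control their base locus. Xie does so with explicit determinants and his moving coefficients method. Brotbek and Darondeau use Wronskians to define a rational map to a universal family over a product of Grassmannians. They show that this map is a morphism, describe an augmented base locus on its target by Nakamaye's theorem, and prove that the map avoids this locus. In both proofs the intersections of coordinate hyperplanes must be examined one at a time. The proof below constructs no differential form, and involves no base locus and no stratification. Its source of positivity is that an ample line bundle stays ample under finite pullback.

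The closest earlier work is~\cite{BD18}. We take from it the use of bihomogeneous equations, the idea of reading $c$ equations and their differentials as $2c$ independent equations in auxiliary variables, and the appeal to an estimate of Benoist~\cite{Ben11}. The reduction to a single example by openness of ampleness comes from~\cite{Bro16}, and the passage to all large degrees is Xie's ``product coup''~\cite{Xie18}. Whatever we need from these four papers is proved below. Reducing modulo $p$ to gain positivity from Frobenius is a method made famous by Mori~\cite{Mor79}, and intersecting a fixed correspondence with the graph of a high power of Frobenius is familiar from a theorem of Hrushovski (see~\cite{Var18}). To our knowledge, two points are new. We take the large exponent in the equations to be a power of the characteristic, so that the auxiliary equations do not depend on it. We then regard their set of solutions as a \emph{finite} scheme over the projectivized cotangent bundle of $M$ itself.

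\section{Outline of the proof of Theorem~\ref{thm:ample}}

We first describe the argument for $M=\PP^N$ over $\overline{\FF}_p$. The full proof, in Sect.~\ref{se:proof} and~\ref{se:codim}, does not rely on this section. Write $P=\PP(\Omega_{\PP^N})$ for the variety of tangent directions $(x,[v])$, and $\pi\colon P\to\PP^N$ for the projection.

\subsection{The equations}
Take general polynomials $G_1(x,z),\dotsc,G_c(x,z)$ of bidegree $(1,2N)$ on $\PP^N\times\PP^N$. For a power $q$ of $p$, write $x^q=(x_0^q,\dotsc,x_N^q)$, and let $X$ be defined by the polynomials $F_j(x)=G_j(x,x^q)$. Since $q$-th powers have zero differential,
\[
\diff F_j=(\diff_xG_j)(x,x^q).
\]

\subsection{A finite scheme which does not depend on $q$}
Forget the relation $z=x^q$, and consider
\[
Y=\{G_j=\diff_xG_j(v)=0\text{ for all }j\}\subset P\times\PP^N .
\]
Over a given point of $P$, these are $2c\geq N$ independently varying equations of degree $2N$ in $z$. Having infinitely many solutions is a condition of codimension greater than $2N$ on such equations, while $\dim P=2N-1$. Hence $Y$ is finite over $P$.

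\subsection{Restriction to the graph of Frobenius}
The line bundle $\Lambda=\OO_P(1)\otimes\pi^*\OO_{\PP^N}(3)$ is ample on $P$, and therefore on $Y$. So $\Lambda^q\boxtimes\OO_{\PP^N}(-3)$ is ample on $Y$ for $q$ large. Setting $z=x^q$ embeds $\PP(\Omega_X)$ in $Y$, and this line bundle restricts to
\[
\OO_P(q)\otimes\pi^*\OO_{\PP^N}(3q-3q)=\OO_P(q).
\]
Thus $\OO_P(1)$ is ample on $\PP(\Omega_X)$. Products of similar equations give the other large degrees. Since ampleness is open, the conclusion passes to general equations and to characteristic zero. The special scheme $X$ is never required to be smooth.

\section{Ampleness for general complete intersections}\label{se:proof}

Let $M$ be a smooth projective variety of dimension $N\geq1$, and let $\pi\colon P=\PP(\Omega_M)\to M$ be the bundle of rank one quotients of $\Omega_M$. The points of $P$ are the pairs $(x,[v])$ with $v\in T_xM\setminus\{0\}$, and $\dim P=2N-1$. For a section $f$ of a line bundle on $M$, consider the closed subsets
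\[
Z^0(f)=\{f(x)=0\}\qquad\text{and}\qquad Z^1(f)=\{f(x)=\diff f(v)=0\}
\]
of $P$. Here $\diff f$ is computed in a local trivialization, whose choice does not affect $Z^1(f)$ by the Leibniz rule.

We call a closed subset $Z\subset P$ \textsl{positive} if $\OO_P(1)|_Z$ is ample; the empty set is positive. If $F_1,\dotsc,F_c$ define a smooth complete intersection $X$, then $\bigcap_jZ^1(F_j)=\PP(\Omega_X)$, and $\OO_P(1)$ restricts to $\OO_{\PP(\Omega_X)}(1)$. So this set is positive exactly when $\Omega_X$ is ample.

We use the following standard facts. In the first two, all schemes are proper over a field.
\begin{itemize}
\item[(A)] Ampleness is preserved by pullback under finite morphisms, and can be tested on the reduced irreducible components \cite[Ex.~III.5.7]{Har77}. It is insensitive to extension of the ground field. In particular, a closed subset of a finite union of positive sets is positive.
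\item[(B)] If $A$ is ample and $B$ is any line bundle, then $A^m\otimes B$ is ample for all large $m$ \cite[Ex.~II.7.5]{Har77}. If $A$ is ample on $M$, then $\OO_P(1)\otimes\pi^*A^m$ is ample on $P$ for all large $m$ \cite[Prop.~1.7.10]{Laz04}.
\item[(C)] Given a proper morphism $\mathcal Z\to S$ of Noetherian schemes, not necessarily flat, and a line bundle on $\mathcal Z$, the points $s\in S$ such that the bundle is ample on $\mathcal Z_s$ form an open set (\cite[Cor.~9.6.4]{EGA}; see also \cite[Thm.~1.2.17]{Laz04}).
\end{itemize}

\subsection{Construction of a finite scheme over $\PP(\Omega_M)$}
With a view to Sect.~\ref{sse:degrees}, we allow some of the equations not to be differentiated. A \textsl{type} is a list $(A_i,\varepsilon_i,\kappa_i)_{1\leq i\leq s}$, where $A_i$ is a very ample line bundle on $M$, $\varepsilon_i\in\{1,2\}$, $\kappa_i\in\{0,1\}$, and
\[
\sum_{i=1}^s(1+\kappa_i)\geq N.
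\]
The basic example has $s=c$ and $\varepsilon_i=\kappa_i=1$ for all $i$.

Fix a type, and set
\[
W_i=H^0(M,A_i^{2N}),\qquad V=\bigoplus_{i=1}^sH^0(M,A_i^{\varepsilon_i})\otimes W_i.
\]
Given a basis $(w_{i\alpha})_\alpha$ of each $W_i$, we write the components of $G\in V$ as $G_i=\sum_\alpha a_{i\alpha}\otimes w_{i\alpha}$. Let $Y_G\subset P\times M$ be the set of points $((x,[v]),z)$ satisfying
\begin{equation}\label{eq:Y}
\begin{aligned}
\sum_\alpha a_{i\alpha}(x)\,w_{i\alpha}(z)&=0&&\text{for all }i,\\
\sum_\alpha\diff a_{i\alpha}(v)\,w_{i\alpha}(z)&=0&&\text{for all $i$ with }\kappa_i=1.
\end{aligned}
\end{equation}
A change of trivialization of $A_i^{\varepsilon_i}$ near $x$ multiplies all the $a_{i\alpha}$ by one unit $u$. The second expression is then replaced by $u(x)$ times itself plus $\diff u(v)$ times the first. So \eqref{eq:Y} defines a closed subset of $V\times P\times M$, with fibers $Y_G$, to which we give the reduced structure.

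\begin{lemm}\label{lemm:finite}
For general $G\in V$, the projection $Y_G\to P$ is finite.
\end{lemm}

\begin{proof}
Let $I\subset V\times P$ be the set of pairs $(G,b)$ such that the fiber of $Y_G$ over $b$ has positive dimension. It is closed, by semicontinuity of fiber dimension for proper morphisms.

Fix $b=(x,[v])$ and trivializations near $x$. The left hand sides of~\eqref{eq:Y}, seen as sections in the variable $z$, define a linear map
\[
V\longrightarrow\bigoplus_{i=1}^sW_i^{\oplus(1+\kappa_i)}.
\]
It is surjective, because $A_i^{\varepsilon_i}$ is very ample, so that $a\mapsto(a(x),\diff a(v))$ maps $H^0(M,A_i^{\varepsilon_i})$ onto $\K^2$. The image of $G$ is a list of at least $N$ sections, whose common zero locus is the fiber of $Y_G$ over $b$. By Lemma~\ref{lemm:codim} below, with $\delta=2N$, the fiber of $I$ over $b$ has codimension greater than $2N$ in $V$.

As $\dim P=2N-1$, we get $\dim I<\dim V$. So for general $G$ the proper morphism $Y_G\to P$ has finite fibers, and is therefore finite.
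\end{proof}

\subsection{Pulling back by Frobenius}
Suppose now that $\K=\overline{\FF}_p$, and fix models of $M$ and of the $A_i$ over a finite field $\FF_{q_0}$. For a power $q$ of $q_0$, let $\varphi_q\colon M\to M$ be the $\K$-morphism obtained by extension of scalars from the $q$-power Frobenius of the model. For line bundles $B$ and local sections $w$ defined over $\FF_{q_0}$, one has
\[
\varphi_q^*B=B^q\qquad\text{and}\qquad\varphi_q^*w=w^q.
\]
We choose the bases $(w_{i\alpha})_\alpha$ to be defined over $\FF_{q_0}$.

\begin{prop}\label{prop:frobenius}
For every sufficiently large power $q$ of $q_0$, and for general sections $f_i\in H^0(M,A_i^{2Nq+\varepsilon_i})$, the set $Z=\bigcap_{i=1}^sZ^{\kappa_i}(f_i)$ is positive.
\end{prop}

\begin{proof}
Fix $G$ as in Lemma~\ref{lemm:finite}. By (B), we can also fix a power $B$ of $A_1$ such that $\Lambda=\OO_P(1)\otimes\pi^*B$ is ample on $P$. Neither choice involves $q$. Since $Y_G\to P$ is finite, the pullback of $\Lambda$ to $Y_G$ is ample. By (B) again, for all large $q$,
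\begin{equation}\label{eq:ample}
\Lambda^q\boxtimes B^{-1}\quad\text{is ample on }Y_G\subset P\times M.
\end{equation}

Let $q$ be a power of $q_0$ satisfying~\eqref{eq:ample}. By (C), applied over the space of all $(f_1,\dotsc,f_s)$, it suffices to find one choice of the $f_i$ for which $Z$ is positive. Take
\[
f_i=\sum_\alpha a_{i\alpha}\,w_{i\alpha}^q.
\]
In a local trivialization of $A_i$ defined over $\FF_{q_0}$, we have $\diff(w_{i\alpha}^q)=0$ and $w_{i\alpha}(x)^q=w_{i\alpha}(\varphi_q(x))$. Thus $f_i(x)$ and $\diff f_i(v)$ are the two expressions in~\eqref{eq:Y}, evaluated at $z=\varphi_q(x)$. Consequently the closed embedding
\[
\gamma\colon P\longrightarrow P\times M,\qquad b\longmapsto\bigl(b,\varphi_q(\pi(b))\bigr),
\]
sends $Z$ into $Y_G$. By~\eqref{eq:ample}, the line bundle
\[
\gamma^*(\Lambda^q\boxtimes B^{-1})=\OO_P(q)\otimes\pi^*B^q\otimes\pi^*B^{-q}=\OO_P(q)
\]
is ample on $Z$.
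\end{proof}

\subsection{Reaching all large degrees}\label{sse:degrees}
Proposition~\ref{prop:frobenius} provides two consecutive degrees. Following Xie~\cite{Xie18}, we obtain the others by multiplying equations.

\begin{prop}\label{prop:degrees}
Let $M,L_1,\dotsc,L_c$ be as in Theorem~\ref{thm:ample}, with $\K=\overline{\FF}_p$. There is an integer $e$ such that, for all $d_1,\dotsc,d_c\geq e^2$, one can find sections $F_j\in H^0(M,L_j^{d_j})$ for which $\bigcap_{j=1}^cZ^1(F_j)$ is positive.
\end{prop}

\begin{proof}
Fix models of $M$ and of the $L_j$ over a finite field. There are only finitely many types with all $A_i$ among $L_1,\dotsc,L_c$ and with $\sum_i(1+\kappa_i)=2c$. Choose one $q$ for which Proposition~\ref{prop:frobenius} holds for all of them, and set $e=2Nq+1$.

An integer $d\geq e^2$ can be written $d=me+r$ with $0\leq r<e\leq m$, and then $d=(m-r)e+r(e+1)$. We may therefore take
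\[
F_j=\prod_lf_{jl},
\]
where each $f_{jl}$ is a section of $L_j^e$ or of $L_j^{e+1}$. If exactly one factor $f_{jl}$ vanishes at $x$, then $\diff F_j(v)$ equals $\diff f_{jl}(v)$ up to a nonzero scalar. Hence
\[
Z^1(F_j)\subseteq\bigcup_lZ^1(f_{jl})\ \cup\ \bigcup_{l<l'}\bigl(Z^0(f_{jl})\cap Z^0(f_{jl'})\bigr).
\]
Every term on the right is defined by two equations. Intersecting over $j$, we find that $\bigcap_jZ^1(F_j)$ is covered by finitely many sets $\bigcap_iZ^{\kappa_i}(f_i)$, in each of which the $f_i$ are factors $f_{jl}$ with distinct indices and $\sum_i(1+\kappa_i)=2c$. By the choice of $q$, each of these sets is positive when the collection $(f_{jl})$ is general. So for general $(f_{jl})$ they are all positive, and we conclude by (A).
\end{proof}

\subsection{Lifting to an arbitrary field}

\begin{proof}[Proof of Theorem~\ref{thm:ample}]
By the usual spreading out \cite[\S\S8, 9, 17.7]{EGA}, there is a finitely generated subring $R\subset\K$ such that $M$ and the $L_j$ come from a smooth projective $R$-scheme $\mathcal M$, with geometrically irreducible fibers of dimension $N$, and from relatively very ample line bundles $\mathcal L_j$. Replace $R$ by its localization at a maximal ideal. Its residue field is finite, so the geometric special fiber $M'$ of $\mathcal M$ is a smooth projective variety over some $\overline{\FF}_p$. Let $e$ be given by Proposition~\ref{prop:degrees} for $M'$.

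By Serre vanishing and cohomology and base change \cite[Thms.~III.5.2, III.12.11]{Har77}, there is $d_0\geq e^2$ such that for $d\geq d_0$ the $R$-modules $H^0(\mathcal M,\mathcal L_j^d)$ are free and their formation commutes with base change. Let $d_1,\dotsc,d_c\geq d_0$, and let $S$ be the affine space over $R$ which parametrizes the $c$-tuples of sections $F_j$ of $\mathcal L_j^{d_j}$. The equations $F_j=\diff F_j=0$, with differentials taken along the fibers of $\mathcal M$, define a closed subscheme
\[
\mathcal Z\subset S\times_R\PP(\Omega_{\mathcal M/R}).
\]
It is proper over $S$, and its geometric fibers are supported on the sets $\bigcap_jZ^1(F_j)$.

By (C), the set of $s\in S$ such that $\OO(1)$ is ample on $\mathcal Z_s$ is open. By Proposition~\ref{prop:degrees}, it is not empty. Since $S$ is irreducible, this set contains the generic point of $S$. As $R\subset\K$, its preimage in $S_{\K}=\prod_jH^0(M,L_j^{d_j})$ is therefore open and dense. In other words, $\bigcap_jZ^1(F_j)$ is positive for general sections $F_j$ on $M$. By Bertini's theorem \cite[Thm.~II.8.18]{Har77}, general sections also define a smooth complete intersection $X$, and then $\Omega_X$ is ample.
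\end{proof}

\section{On systems of equations with infinitely many solutions}\label{se:codim}

It remains to prove the estimate used in Lemma~\ref{lemm:finite}. It is a weak form of a bound derived in~\cite[Sect.~3]{BD18} from \cite[Lemme~2.3]{Ben11}, with $M$ in place of $\PP^N$. The argument is the same, and is included to keep the paper self-contained.

\begin{lemm}\label{lemm:codim}
Let $A_1,\dotsc,A_r$ be very ample line bundles on a projective variety $M$ of dimension $N\leq r$, let $\delta\geq1$, and set $W_i=H^0(M,A_i^\delta)$. The tuples $(g_1,\dotsc,g_r)$ whose common zero locus has positive dimension form a subset of codimension greater than $\delta$ in $W_1\times\dotsb\times W_r$.
\end{lemm}

\begin{proof}
Let $T\subset M$ be a subvariety of positive dimension. Since $A_i$ is very ample, it has sections $\sigma,\tau$ whose ratio is a nonconstant rational function on $T$. The sections $\sigma^\delta,\sigma^{\delta-1}\tau,\dotsc,\tau^\delta$ are then linearly independent on $T$. So the elements of $W_i$ vanishing on $T$ form a subspace of codimension greater than $\delta$.

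For $0\leq i\leq N$, let $\Sigma_i\subset W_1\times\dotsb\times W_i$ be the closed set on which
\[
\dim\{g_1=\dotsb=g_i=0\}>N-i.
\]
We show by induction that $\Sigma_i$ has codimension greater than $\delta$, starting from $\Sigma_0=\varnothing$. The part of $\Sigma_i$ lying over $\Sigma_{i-1}$ has such a codimension by the induction hypothesis. Suppose that $(g_1,\dotsc,g_{i-1})\notin\Sigma_{i-1}$. Then $(g_1,\dotsc,g_i)$ lies in $\Sigma_i$ only if $g_i$ vanishes on one of the finitely many components of $\{g_1=\dotsb=g_{i-1}=0\}$ of dimension $N-i+1\geq1$. By the first paragraph, this confines $g_i$ to a subset of codimension greater than $\delta$ in $W_i$, which completes the induction.

The set in the statement is contained in $\Sigma_N\times W_{N+1}\times\dotsb\times W_r$, and the lemma follows.
\end{proof}

\end{document}
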